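# Modular Hilbert ideals: counterexamples to the Derksen–Kemper conjecture, and bounds for cyclic Sylow subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Derksen and Kemper conjectured that the Hilbert ideal of every representation of a finite group $G$ is generated in degree at most $|G|$. We disprove this over every field of characteristic $p>0$. If the Sylow $p$-subgroup of $G$ is neither cyclic nor a Klein four-group, there is no bound depending only on $G$. If it is cyclic, such a bound exists, and the conjectured bound holds when $p=2$ or $p^2\nmid |G|$. The positive results come from an equivariant version of the subspace arrangement method of Derksen and Sidman.

## 1. Introduction

Fix a field $k$ of characteristic $p>0$. Let $G$ be a finite group, $V$ a finite-dimensional $kG$-module, and $S=k[V]$, with homogeneous maximal ideal $\mathfrak m$. The *Hilbert ideal* $\mathfrak h\subset S$ is generated by the homogeneous invariants of positive degree. Let $h(G,V)$ be the largest degree of a minimal generator of $\mathfrak h$, that is, the top degree of $\mathfrak h/\mathfrak m\mathfrak h$. Put $h(G)=\sup_V h(G,V)$.

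If $p\nmid|G|$, the algebra $S^G$ is generated in degree at most $|G|$ [F1, Fo]. If $p$ divides $|G|$, there is no bound for $S^G$ independent of $V$ [Ri]. The following conjecture says that Noether's bound survives for the ideal.

**Conjecture** (Derksen–Kemper [DK, Conjecture 3.8.6(b)]). $h(G)\le |G|$.

**Previous results.** In the modular case the conjecture was known for:

- $p$-permutation modules (Fleischmann [F1, F2]);
- indecomposable modules for $C_p$ (Sezer [Se]), and arbitrary $C_p$-modules by combining [FSSW, Lemma 3.2] with [ES, Theorem 2];
- dihedral groups of twice odd order in characteristic 2 (Kohls–Sezer [KS]);
- modules for the Klein four-group with no regular summand (Elmer–Sezer [ES]).

For general $G$, Symonds' theorem [Sy] gives $h(G,V)\le (|G|-1)\dim V$ when $|G|,\dim V\ge2$. To my knowledge, no counterexample to the conjecture was known.

**New results.** Let $P$ be a Sylow $p$-subgroup of $G$.

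**Theorem A.** *If $P$ is neither cyclic nor $C_2\times C_2$, then $h(G)=\infty$. If moreover $k$ is algebraically closed, then for every $N\ge1$ there is a module $V$ with*
$$h(G,V)\ge N+1,\qquad \dim V\le [G:P](4N+c_p),$$
*where $c_2=256$ and $c_p=4p^2$ for odd $p$.*

Thus the conjecture fails over every field of positive characteristic, and for these groups Symonds' linear dependence on $\dim V$ has the correct order.

**Theorem B.** *Suppose that $P$ is cyclic.*

1. *If $p=2$ or $|P|=p$, then $h(G)\le|G|$.*
2. *In all cases $h(G)\le C\cdot[G:P]$, for a constant $C$ depending only on $P$ and $k$.*

**Corollary.** *For odd $p$, we have $h(G)<\infty$ if and only if $P$ is cyclic. For $p=2$ and $P\not\cong C_2\times C_2$, the conjecture holds for $G$ if and only if $P$ is cyclic.*

Two cases are not decided here: Sylow subgroup $C_2\times C_2$, and the exact bound $|G|$ when $P$ is cyclic of odd order at least $p^2$.

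**Method.** Derksen and Sidman [DS] proved that the ideal of $n$ linear subspaces is $n$-regular. Following Conca and Herzog [CH], they compare this ideal with products of ideals of smaller arrangements, so that each subspace costs one degree. Applied to the graphs $\{y=gx\}\subset V\times V$, as proposed by Derksen [De], this gives Noether's bound when averaging over $G$ is possible.

In the modular case we replace averaging by an equivariant statement. For $n$ graphs, every form in $y$ of degree at least $n$ extends to a polynomial in $(x,y)$ vanishing on the arrangement. We ask for the extension to commute with $P$. For cyclic 2-groups and for $C_p$ this is possible at the same cost of one degree per subspace (Theorem 3.1), which gives Theorem B(1).

Section 4 shows that for the groups of Theorem A no uniform degree suffices. The obstruction is a weight with values in the additive group of the field. It adds under tensor products, and long minimal zero-sum sequences of weights produce minimal generators of high degree. Section 4 can be read independently of Sections 2 and 3.

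We use the following standard facts about a finite $p$-group $P$. Free $kP$-modules are injective. The tensor product of a module induced from $Q\le P$ with any module is induced from $Q$. If $P$ is cyclic, its indecomposable modules are the Jordan blocks of sizes $1,\dots,|P|$.

## 2. Equivariant lifting

Let $P$ be a finite $p$-group acting on $V$. Put $W=V^*$, so that $S=\operatorname{Sym}W$. For $r\ge0$ let $D_r=k[V^r\times V]$, with vector variables $x_1,\dots,x_r,y$. The group $P$ acts **on $y$ only**. Let $\rho:D_r\to S$ set all $x_i$ equal to zero.

For $\varepsilon\in\{0,1\}$ consider the $r|P|+\varepsilon$ subspaces
$$\{y=ux_i\}\quad(u\in P,\ 1\le i\le r),\qquad\text{together with }\{y=0\}\text{ if }\varepsilon=1 .$$
Let $J_{r,\varepsilon}\subset D_r$ be the intersection of their linear ideals. It is $P$-stable.

**Definition.** A $P$-map $\alpha:M\to S$ is *$(r,\varepsilon)$-liftable* if $\alpha=\rho\tilde\alpha$ for some $P$-map $\tilde\alpha:M\to J_{r,\varepsilon}$. A submodule of $S$ is liftable if its inclusion is.

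The *product* of $\alpha:M\to S$ and $\alpha':M'\to S$ is the map $m\otimes m'\mapsto\alpha(m)\alpha'(m')$. We regard an invariant as a $P$-map $k\to S$.

**Lemma 2.1.**

(a) *Sums of $(r,\varepsilon)$-liftable maps are $(r,\varepsilon)$-liftable, and so is any map factoring through such a map.*

(b) *The product of an $(r,\varepsilon)$-liftable map and an $(r',\varepsilon')$-liftable map is $(r+r',\max(\varepsilon,\varepsilon'))$-liftable.*

(c) *Every $P$-map to $S$ is $(0,0)$-liftable, and every $P$-map to $\mathfrak m$ is $(0,1)$-liftable. Every invariant in $\mathfrak m$ is $(1,0)$-liftable.*

(d) *Let $\varphi:\operatorname{Sym}W'\to S$ be an equivariant algebra map with $\varphi(W')\subset\mathfrak m$. If $\alpha:M\to\operatorname{Sym}W'$ is $(r,\varepsilon)$-liftable, so is $\varphi\alpha$.*

(e) *Let $Q\le P$ have index $s$. If $S_d$ is $(rs,\varepsilon)$-liftable for $Q$, then every $P$-map $\operatorname{Ind}_Q^PM\to S_d$ is $(r,\varepsilon)$-liftable for $P$.*

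(f) *If $P=1$ and $d\ge r+\varepsilon$, then $S_d$ is $(r,\varepsilon)$-liftable.*

*Proof.* Part (a) is clear. For (b), multiply the lifts, using disjoint sets of variables $x_i$: the product of the ideals of two arrangements lies in the ideal of their union. For (c), use $\alpha(m)(y)$ in the first two cases and $f(y)-f(x_1)$ in the third.

In (d), $\varphi$ corresponds to an equivariant polynomial map $\Phi$ with $\Phi(0)=0$. Substitute $\Phi(x_i)$ and $\Phi(y)$ in the lift of $\alpha$.

For (e), write $P=\bigsqcup_j Qu_j$ and substitute the $rs$ vectors $u_jx_i$ in the lift for $Q$. This gives a $Q$-map $S_d\to J_{r,\varepsilon}$ that is a section of $\rho$. Compose it with $M\to S_d$ and extend to $\operatorname{Ind}_Q^PM$ by Frobenius reciprocity.

For (f), apply (b) and (c) to each monomial. ∎

**Proposition 2.2.** *Let $P$ be a Sylow $p$-subgroup of $G$, of index $r$, and let $V$ be a $kG$-module. If $S_d$ is $(r,1)$-liftable for $P$, then $S_d^G\subset\mathfrak m\mathfrak h$.*

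*Proof.* Write $G=\bigsqcup_i Pg_i$. Given $f\in S_d^G$, substitute $x_i=g_ix$ in its lift. We obtain a polynomial $F(x,y)$, invariant under $P$ acting on $y$, such that
$$F(0,y)=f(y),\qquad F(x,0)=0,\qquad F(x,gx)=0\quad(g\in G).$$
These identities persist when we replace $F$ by $r^{-1}\sum_{g\in G/P}gF$, with $G$ acting on $y$. Then
$$F=f(y)+\sum_j a_j(x)f_j(y),\qquad a_j\in\mathfrak m,\quad f_j\in S^G\cap\mathfrak m .$$
Setting $y=x$ gives $f=-\sum_j a_jf_j$. ∎

## 3. Cyclic Sylow subgroups

Theorem B follows from Proposition 2.2 and the next theorem.

**Theorem 3.1.** *Let $P$ be a cyclic $p$-group of order $q$.*

1. *If $q=p$ or $p=2$, then for every $V$ the module $S_d$ is $(r,\varepsilon)$-liftable whenever $d\ge rq+\varepsilon$.*
2. *In general there is a constant $C$, independent of $V$ and $r$, such that $S_d$ is $(r,1)$-liftable whenever $d>Cr$.*

We need one more standard fact. If $H\le\mathfrak S_d$ has index prime to $p$, the natural surjection $(W^{\otimes d})_H\to\operatorname{Sym}^dW$ has a $GL(W)$-equivariant section, namely the transfer divided by the index. So the following multiplication maps split:

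- $W^{\otimes d}\to S_d$, if $d<p$;
- $S_{d-1}\otimes S_1\to S_d$, if $p\nmid d$;
- $\operatorname{Sym}^n(S_2)\to S_{2n}$, if $p=2$, since $\mathfrak S_2\wr\mathfrak S_n$ has odd index in $\mathfrak S_{2n}$.

### 3.1. Groups of order $p$

**Lemma 3.2.** *If $|P|=p$, then $S_p$ is $(1,0)$-liftable.*

The proof combines translation along fixed vectors, as in [ES], with a product of linear forms similar to that in [FSSW].

*Proof.* Let $\mathfrak a\subset S$ be the ideal of $V^P$, and choose a linear projection $\pi:V\to V^P$. The map $\theta(f)=f(y-\pi x)$ from $S_p$ to $D_1$ is equivariant, and $\rho\theta=\mathrm{id}$. Restriction to the $p$ graphs is an equivariant map
$$\operatorname{res}:D_1\to\operatorname{Map}(P,S),\qquad F\mapsto\big(u\mapsto F(x,ux)\big),$$
with kernel $J_{1,0}$. Since $ux-\pi x$ vanishes for $x\in V^P$, the image of $\operatorname{res}\circ\,\theta$ lies in the free $kP$-module $E=\operatorname{Map}(P,(\mathfrak a^p)_p)$.

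For $\ell\in\mathfrak a_1$ and $w_u\in W$, the polynomial
$$\ell(x)\prod_{u\ne1}w_u(y-ux)$$
lies in $\ker\rho$ and vanishes on the graphs indexed by $u\neq1$. On $y=x$ it equals $\ell(x)\prod_{u\ne1}w_u(x-ux)$. These values span $(\mathfrak a^p)_p$, because $V^u=V^P$ for $u\ne1$. Taking $P$-translates gives $E\subset\operatorname{res}(\ker\rho)$.

As $E$ is free, there is a $P$-map $\eta:E\to\ker\rho$ with $\operatorname{res}\circ\,\eta=\mathrm{id}$. The required lift is $\theta-\eta\circ\operatorname{res}\circ\,\theta$. ∎

Let $W_m$ be the Jordan block of size $m\le p$, let $w$ generate it, and put $\mathcal N=\prod_{u\in P}uw$. We recall the periodicity of Almkvist and Fossum [AF]:
$$\operatorname{Sym}^dW_m=\mathcal N\cdot\operatorname{Sym}^{d-p}W_m\oplus(\text{free})\qquad(d\ge p).\tag{1}$$
To see this, it suffices to show that $\operatorname{Sym}(W_m)/(\mathcal N)$ is free in each degree $d>p-m$. For $m=p$, its monomial basis in degree $d$ is permuted freely. To pass from $m+1$ to $m$, divide by the fixed linear form of $W_{m+1}$. This form is a nonzerodivisor modulo $\mathcal N$, and a quotient of a free module by a free submodule is free.

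*Proof of Theorem 3.1(1) for $q=p$.* Write $W=\bigoplus_j W^{(j)}$ as a sum of Jordan blocks. By (1), $S_d$ is a direct sum of a free module and modules
$$\mathcal N_1\cdots\mathcal N_a\cdot\bigotimes_j\operatorname{Sym}^{b_j}W^{(j)},\qquad b_j<p,$$
where the $\mathcal N_i$ are invariants of degree $p$. The free part is $(r,\varepsilon)$-liftable by Lemma 2.1(e),(f).

Since $b_j<p$, the inclusion of each other summand factors through the product of the $\mathcal N_i$ and $\sum b_j$ copies of $W\to S$. Group these factors into $r$ groups of degree $p$ and a remainder of degree $d-rp\ge\varepsilon$. Each group is $(1,0)$-liftable by Lemma 3.2, and the remainder is $(0,\varepsilon)$-liftable. Apply Lemma 2.1(b). ∎

### 3.2. Cyclic 2-groups

Let $p=2$ and $q\ge2$, and let $z$ be the involution in $P$. Much finer information on symmetric powers is available in [HiS]. We prove what we need directly.

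**Lemma 3.3.** *Suppose that every Jordan block of $W$ has size greater than $q/2$. Then $\operatorname{Sym}^2W=F\oplus M$, where $z$ acts trivially on $M$, and $F$ has a basis that is permuted freely by $P$ and consists of products of two linear forms.*

*Proof.* Let $W$ have $\ell$ blocks, and write $W=F_0/L$ with $F_0=(kP)^\ell$. Put $s=\dim L$ and $i=\ell q/2-s$.

On a block of size $m>q/2$, the operator $z-1$ has rank $m-q/2$. So $W$ has a basis consisting of $i$ pairs exchanged by $z$ and $s$ vectors fixed by $z$. Counting quadratic monomials, the rank of $z-1$ on $\operatorname{Sym}^2W$ is
$$\tfrac12\left[\binom{2i+s+1}{2}-i-\binom{s+1}2\right]=i(i+s)=\ell iq/2.\tag{2}$$

Let $\operatorname{Tr}=\sum_{u\in P}u$. In the permutation basis of $F_0$, the only quadratic monomials with nontrivial stabilizer are the $\ell q/2$ monomials $e\cdot ze$. The others form $\ell^2q/2$ free orbits, so $\dim\operatorname{Tr}(\operatorname{Sym}^2F_0)=\ell^2q/2$.

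The kernel of $\operatorname{Sym}^2F_0\to\operatorname{Sym}^2W$ is a quotient of $L\otimes F_0\cong(kP)^{\ell s}$. It therefore has at most $\ell s$ Jordan blocks, and its fixed space has dimension at most $\ell s$. Hence
$$\dim\operatorname{Tr}(\operatorname{Sym}^2W)\ge\ell^2q/2-\ell s=\ell i .$$

Choose $\ell i$ products of two linear forms whose traces are linearly independent. They generate a free submodule $F$ of rank $\ell i$, which is a direct summand. The rank of $z-1$ on $F$ is already $\ell iq/2$. By (2), $z$ acts trivially on a complement. ∎

*Proof of Theorem 3.1(1) for $p=2$.* We use induction on $q$, for all $V,r,\varepsilon$ at once. The case $q=1$ is Lemma 2.1(f). Let $q\ge2$, and let $Q\le P$ have index 2. The theorem holds for $Q$ and for $P/\langle z\rangle$.

If $d$ is odd, then $d-1\ge rq$ and $S_{d-1}\otimes S_1\to S_d$ splits. By Lemma 2.1(b),(c), it therefore suffices to treat $d=2n$. In that case $n\ge rq/2+\varepsilon$, and it is enough to lift the map $\operatorname{Sym}^n(S_2)\to S_d$.

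Write $W=W'\oplus W''$, where the blocks of $W'$ have size at most $q/2$ and those of $W''$ are larger. Then $z$ acts trivially on $W'$. Lemma 3.3, applied to $W''$, gives
$$S_2=F\oplus M\oplus(W'\otimes W''),$$
with $F$ as in that lemma and $z$ trivial on $M$. Here $M$ includes $\operatorname{Sym}^2W'$. So we must lift each map
$$\operatorname{Sym}^cF\otimes\operatorname{Sym}^aM\otimes\operatorname{Sym}^b(W'\otimes W'')\to S_d,\qquad a+b+c=n .$$

Decompose $\operatorname{Sym}^cF$ according to the orbits of monomials in the given basis of $F$. A nontrivial orbit spans a module induced from $Q$. The corresponding summand is then liftable by Lemma 2.1(e) and the theorem for $Q$, since $d\ge 2r|Q|+\varepsilon$.

A fixed monomial occurs only when $c=jq$, and it is a product of $j$ orbit products of basis elements. Each basis element is a product of two linear forms, so the image of this monomial in $S$ is a product of $2j$ invariants of positive degree. If $2j>r$, Lemma 2.1(b),(c) finishes the proof for this summand.

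Suppose $2j\le r$. The fixed monomial is $(2j,0)$-liftable. The map from the other two tensor factors to $S$ factors through
$$\operatorname{Sym}^{a+b}(M\oplus W')\otimes\operatorname{Sym}^bW''\to S .$$
Now $M\oplus W'$ is a module for $P/\langle z\rangle$, and
$$a+b=n-jq\ge(r-2j)\,q/2+\varepsilon .$$
By the theorem for $P/\langle z\rangle$ and Lemma 2.1(d), the map $\operatorname{Sym}^{a+b}(M\oplus W')\to S$ is $(r-2j,\varepsilon)$-liftable. Lemma 2.1(b) completes the proof. ∎

### 3.3. Arbitrary cyclic $p$-groups

We use Cohen's theorem ([Co]; see also [HS, Theorem 1.1]): *an ideal of $k[t_{ij}:1\le i\le n,\ j\in\mathbb N]$ that is stable under permutations of the index $j$ is generated by finitely many orbits.*

*Proof of Theorem 3.1(2).* Let $U$ be the direct sum of the $q$ indecomposable $kP$-modules. Every finite-dimensional module is a summand of a sum of copies of $U$.

*Step 1. There is $e\ge1$ such that $S_d$ is $(1,0)$-liftable for all $V$ and all $d\ge e$.*

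Let $R=\operatorname{Sym}(\bigoplus_{j\in\mathbb N}U_j)$, where the $U_j$ are copies of $U$. In $R\otimes\operatorname{Sym}(\bigoplus_jU_j^*)$, consider the ideal generated by all the spaces $(R\otimes U_j^*)^P=\operatorname{Hom}_P(U_j,R)$. By Cohen's theorem, it is generated by the elements of these spaces of $R$-degree less than some $e$. Taking the component linear in $U_1^*$, we see that every $P$-map $\alpha:U\to R_d$ with $d\ge e$ has the form
$$\alpha=\sum_j a_j\alpha_j,\qquad a_j\in R_+,\quad\alpha_j\in\operatorname{Hom}_P(U,R).$$

Since $S$ is an equivariant graded retract of $R$, the same holds with $S$ in place of $R$. The map
$$m\mapsto\alpha(m)(y)-\sum_ja_j(x)\,\alpha_j(m)(y)$$
is equivariant. Its image vanishes on $y=x$, hence on every graph $y=ux$. So every $P$-map $U\to S_d$ is $(1,0)$-liftable, and therefore so is $S_d$.

*Step 2.* For each Jordan block $W_m$, the algebra $(\operatorname{Sym}W_m)^P$ is finitely generated, and $\operatorname{Hom}_P(U,\operatorname{Sym}W_m)$ is a finitely generated module over it. Let $c\ge1$ bound the degrees of all these algebra and module generators, for all $m\le q$.

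The inclusion of $\operatorname{Sym}^dW_m$ is then a sum of maps factoring through products of homogeneous $P$-maps of degree at most $c$. Taking tensor products over the blocks of $W$, the same is true of $S_d$.

If $d>r(e+c)$, we can group the factors of such a product into $r$ groups, each of degree between $e$ and $e+c$, and a remainder of positive degree. By Step 1 and Lemma 2.1, the product is $(r,1)$-liftable. Take $C=e+c$. ∎

## 4. Counterexamples

### 4.1. Reductions

The third part of the next lemma is the usual argument for Noether numbers of subgroups [Sc].

**Lemma 4.1.**

1. *$h(G,V)$ is unchanged by field extension and by inflation from a quotient group.*
2. *If $V'$ is a direct summand of $V$, then $h(G,V')\le h(G,V)$.*
3. *If $V'$ is a module for a subgroup $P\le G$, then $h(P,V')\le h(G,\operatorname{Ind}_P^GV')$.*

*Proof.* Part 1 is clear. For the other parts it suffices to show that restriction to $V'$ maps invariants onto invariants, since it then maps one Hilbert ideal onto the other. In part 2, extend an invariant using the projection $V\to V'$. In part 3, write the induced module as $\bigoplus_i g_iV'$ with $g_1=1$. A homogeneous $P$-invariant $f$ of positive degree is the restriction of the $G$-invariant $\sum_i g_iv_i\mapsto\sum_i f(v_i)$. ∎

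A noncyclic $p$-group has a quotient $C_p\times C_p$. If $p=2$ and $|P|\ge8$, the kernel of this quotient has a subgroup of index 2 that is normal in $P$. So a group $P$ as in Theorem A has a quotient $E$ of one of the following kinds.

- **$p$ odd.** $E=\langle\sigma\rangle\times\langle z\rangle\cong C_p\times C_p$. We put $\tau=\sigma$.
- **$p=2$.** $E$ is one of $C_2^3$, $C_4\times C_2$, $D_8$, $Q_8$. It has a presentation on generators $\sigma,\tau,z$ in which $z$ is central and
$$z^2=1,\qquad\sigma^2=z^\lambda,\qquad\tau^2=z^\mu,\qquad\sigma\tau=\tau\sigma z^\nu,$$
for some $\lambda,\mu,\nu\in\{0,1\}$.

In both cases $z$ is central, and $\sigma$ and $\tau$ commute on $z$-fixed vectors. Put
$$X=z-1,\qquad Y=\sigma-1,\qquad Z=\tau-1 .$$
Until Section 4.5 we work over $k=\overline{\mathbb F}_p$.

### 4.2. An additive weight

**Definition.** A *weighted module* $(M,U,T)$ consists of a $kE$-module $M$, a subspace $U\subset M^z$, and a linear map $T:U\to U$ with the following property. For each $u\in U$ there are $b,c,w\in M$ such that
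$$Yu=Xb,\qquad Zu=Xc,\qquad Zb+Yc=Tu+Xw.\tag{3}$$

**Lemma 4.2.** *If $T$ is invertible, every $E$-invariant linear form on $M$ vanishes on $U$.*

*Proof.* Such a form kills $XM+YM+ZM$, which contains $TU$ by (3). ∎

**Lemma 4.3.** *If $(M,U,T)$ and $(M',U',T')$ are weighted modules, so is*
$$(M\otimes M',\ U\otimes U',\ T\otimes1+1\otimes T').$$

*Proof.* Write $\equiv$ for congruence modulo $X(M\otimes M')$. We use three elementary facts.

(i) $(g-1)(m\otimes m')=(g-1)m\otimes m'+gm\otimes(g-1)m'$ for $g\in E$.

(ii) If $Xm=0$, then $m\otimes Xm'=X(m\otimes m')\equiv0$. The same holds with the factors exchanged.

(iii) If $X^2m'=0$, then $Xm\otimes m'+m\otimes Xm'\equiv0$. Indeed, this sum equals $X(m\otimes m')-Xm\otimes Xm'$, and (ii) applies to the last term.

The conditions (3) are linear, so it suffices to treat a tensor $u\otimes u'$. Choose $b,c$ for $u$ and $b',c'$ for $u'$ as in (3). Since $Yu'$ and $Zu'$ are $z$-fixed, we have $X^2b'=X^2c'=0$. Put
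$$\hat b=b\otimes u'+\sigma u\otimes b',\qquad \hat c=c\otimes u'+\tau u\otimes c'.$$
By (i) and (ii), $X\hat b=Y(u\otimes u')$ and $X\hat c=Z(u\otimes u')$.

We have $Z\sigma u=\sigma Zu=X\sigma c$ and $Y\tau u=\tau Yu=X\tau b$. Hence (i) gives
$$
\begin{aligned}
Z\hat b&=Zb\otimes u'+\tau b\otimes Xc'+X\sigma c\otimes b'+\tau\sigma u\otimes Zb',\\
Y\hat c&=Yc\otimes u'+\sigma c\otimes Xb'+X\tau b\otimes c'+\sigma\tau u\otimes Yc'.
\end{aligned}
$$
When we add these, the four middle terms form two pairs, each congruent to zero by (iii). Using $\tau\sigma u=\sigma\tau u$, then (3) and (ii), we obtain
$$Z\hat b+Y\hat c\equiv Tu\otimes u'+\sigma\tau u\otimes T'u'.$$
Finally, $\sigma\tau u-u=X(b+\sigma c)$ and $T'u'$ is $z$-fixed. So $\sigma\tau u\otimes T'u'\equiv u\otimes T'u'$ by (ii). ∎

### 4.3. Modules of arbitrary weight

Put $\Lambda=\{0\}$ for odd $p$, and $\Lambda=\mathbb F_4$ for $p=2$.

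**Lemma 4.4.** *For every $t\in k$ there is a weighted module $(M_t,U,T)$, with $\dim M_t\le4$ and $U\ne0$, such that all eigenvalues of $T$ lie in $t+\Lambda$. Moreover, there is a weighted module $(M_t^*,U^*,-T^*)$, where $U^*\subset M_t^*$ is a subspace pairing perfectly with $U$ and $T^*$ is the transpose.*

*Proof.* Take a vector space $U$ with elements $\alpha,\alpha'\in U$ and linear forms $\beta,\beta'$ on $U$, specified below. On $M_t=kv\oplus U\oplus ks$ define
$$Xv=s,\qquad Yv=\alpha,\qquad Zv=\alpha',$$
$$Xu=0,\qquad Yu=\beta(u)s,\qquad Zu=\beta'(u)s\qquad(u\in U),$$
and let $X,Y,Z$ kill $s$. Every product of three of these operators is zero, as is every product of two that involves $X$.

For odd $p$, take $U=k\alpha$, $\alpha'=\alpha$, $\beta'=\beta$ and $\beta(\alpha)=t/2$. Then $1+Y$ and $1+X$ commute and have order $p$, so $M_t$ is a $kE$-module.

For $p=2$, take $U=k\alpha\oplus k\alpha'$ and
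$$\beta(\alpha)=\lambda,\qquad\beta(\alpha')=t+\nu,\qquad\beta'(\alpha)=t,\qquad\beta'(\alpha')=\mu .$$
Then $Y^2=\lambda X$, $Z^2=\mu X$ and $YZ=ZY+\nu X$. These give the defining relations of $E$.

In both cases (3) holds with $b=\beta(u)v$, $c=\beta'(u)v$, $w=0$ and
$$Tu=\beta(u)\alpha'+\beta'(u)\alpha .$$
For odd $p$ this is $T=t$. For $p=2$ it is
$$T=t\cdot\mathrm{id}+B,\qquad B=\begin{pmatrix}0&\mu\\ \lambda&\nu\end{pmatrix}.\tag{4}$$
The matrix $B$ has entries in $\mathbb F_2$, so its eigenvalues lie in $\mathbb F_4$.

For the dual, identify $U^*$ with the forms vanishing on $v$ and $s$, and let $v^*,s^*$ be the remaining coordinate forms. The action is $g\varphi=\varphi\circ g^{-1}$. We have $Xs^*=-v^*$, and for $\varphi\in U^*$,
$$X\varphi=0,\qquad Y\varphi=-\varphi(\alpha)v^*,\qquad Z\varphi=-\varphi(\alpha')v^* .$$
So we may take $b=\varphi(\alpha)s^*$ and $c=\varphi(\alpha')s^*$. Modulo $XM_t^*=kv^*$ we have $Ys^*\equiv-\beta$ and $Zs^*\equiv-\beta'$. Therefore
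$$Zb+Yc\equiv-\varphi(\alpha)\beta'-\varphi(\alpha')\beta=-\varphi\circ T .\qquad∎$$

### 4.4. A minimal generator of degree $N+1$

**Proposition 4.5.** *For every $N\ge1$ there is a $kE$-module $V$ with $\dim V\le4N+c_p$ whose Hilbert ideal has a minimal generator of degree $N+1$.*

*Proof.* Choose $t_1,\dots,t_N\in k$ whose images in $k/\Lambda$ are linearly independent over $\mathbb F_p$. For $1\le i\le N$, let $(V_i,U_i,T_i)$ be the weighted module $M_{t_i}$. By Lemmas 4.3 and 4.4,
$$V_0=V_1^*\otimes\cdots\otimes V_N^*,\qquad U_0=U_1^*\otimes\cdots\otimes U_N^*$$
form a weighted module whose operator $T_0$ has all eigenvalues in $t_0+\Lambda$, where $t_0=-(t_1+\dots+t_N)$. Our choice ensures that
$$\sum_{i\in A}t_i\notin\Lambda\qquad\text{for every nonempty proper subset }A\subset\{0,\dots,N\}.\tag{5}$$

Put $V=V_0\oplus\cdots\oplus V_N$, and define an invariant of degree $N+1$ by
$$f(v_0,\dots,v_N)=\langle v_0,\ v_1\otimes\cdots\otimes v_N\rangle .$$
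Choose a point $\mathbf u=(u_0,\dots,u_N)$ with $u_i\in U_i$ and $f(\mathbf u)=1$.

Suppose that $f\in\mathfrak m\mathfrak h$. The group preserves the $\mathbb N^{N+1}$-grading of $k[V]$, and $f$ has multidegree $(1,\dots,1)$. Hence $f=\sum_j a_jf_j$, where each $f_j$ is an invariant that is multilinear in the variables $(v_i)_{i\in A_j}$ and independent of the others, for some nonempty proper subset $A_j$.

Regard $f_j$ as an invariant linear form on $\bigotimes_{i\in A_j}V_i$. By Lemma 4.3 this is a weighted module, and the eigenvalues of its operator lie in $\sum_{i\in A_j}t_i+\Lambda$. They are nonzero by (5). Lemma 4.2 gives $f_j(\mathbf u)=0$ for every $j$, contradicting $f(\mathbf u)=1$. Thus $f$ is a minimal generator of $\mathfrak h$.

It remains to reduce the dimension. Let $U_0'=k[T_0]u_0$. For odd $p$ this space has dimension 1. For $p=2$, the matrix $B$ in (4) satisfies $B^8=B^2$, as does every $2\times2$ matrix over $\mathbb F_2$. A sum of commuting operators satisfying this identity satisfies it too. So the identity holds for $T_0-t_0$, and $\dim U_0'\le8$.

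Let $V_0'\subset V_0$ be the submodule generated by a basis of $U_0'$ together with elements $b,c,w$ as in (3) for each basis vector. Then $(V_0',U_0',T_0|_{U_0'})$ is a weighted module, $u_0\in U_0'$, and
$$\dim V_0'\le4|E|\dim U_0'\le c_p .$$
The argument above applies unchanged with $V_0'$ in place of $V_0$. ∎

For example, let $p=3$ and let $t_1,\dots,t_9$ be a basis of $\mathbb F_{3^9}$ over $\mathbb F_3$. We obtain a representation of $C_3\times C_3$, of dimension at most $9\cdot3+36=63$, whose Hilbert ideal needs a generator of degree $10$.

### 4.5. Proof of Theorem A

Inflate the module of Proposition 4.5 from $E$ to $P$ and induce it to $G$. By Lemma 4.1, the result is an $\overline{\mathbb F}_pG$-module $V$ with $h(G,V)\ge N+1$ and $\dim V\le[G:P](4N+c_p)$. Extending scalars proves the theorem over every algebraically closed field of characteristic $p$.

The module $V$ is obtained by extension of scalars from a module $V'$ over a finite field $\mathbb F$. Let $V''$ be $V'$ regarded as an $\mathbb F_pG$-module. Then $V'$ is a direct summand of $\mathbb F\otimes_{\mathbb F_p}V''$, so $h(G,V'')\ge N+1$ by Lemma 4.1. Extending scalars from $\mathbb F_p$ and letting $N$ grow gives $h(G)=\infty$ over every field of characteristic $p$. ∎
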